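\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{colon}{8pt}{8pt}{\normalfont}{}{\bfseries}{:}{.5em}{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gB}{\mathfrak B}
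\newcommand{\bH}{\mathbf H}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\loc}{loc}

\begin{document}

\begin{center}
{\LARGE\bf Coherent sheaves on generic\\[1mm] compact K\"ahler manifolds}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that the very general fibres of any family of compact K\"ahler
manifolds have equivalent categories of coherent sheaves, and that there
are only countably many such categories altogether. These equivalences
may act on the scalars by an automorphism of $\C$. They can be made
$\C$-linear when one complex structure recurs densely in the family, by
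isomorphisms which fix its Hodge classes. This gives an ergodic
explanation of Verbitsky's theorems on generic tori and K3 surfaces, and
applies to manifolds with arbitrary subvarieties. For example, a K3
surface of Picard number at most 17 is determined by its coherent
sheaves if and only if it is projective.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

By a theorem of Gabriel \cite{Ga}, a projective manifold $X$ is
determined by the $\C$-linear category $\Coh(X)$ of coherent sheaves.
Verbitsky discovered that this fails for K\"ahler manifolds. All generic
K3 surfaces have the same category of coherent sheaves, and so do all
generic tori of a given dimension $\geq2$ (\cite{V1}, \cite{V2}). This
raises the question of how $\Coh(X)$ depends on the complex structure
for an arbitrary compact K\"ahler manifold.

The proofs in \cite{V1}, \cite{V2} move sheaves along a twistor space.
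They rely on a description of all sheaves on the manifolds in question:
the singularities are isolated and the double duals are locally free.
In general there is no twistor space, and no such description. We give
an argument which needs neither.

Throughout, a {\bf family} is a smooth proper map of complex spaces
whose fibres are connected K\"ahler manifolds. {\bf Very general} means
outside a countable union of locally closed, nowhere dense analytic
subsets. An {\bf equivalence} $\Coh(X)\cong\Coh(Y)$ is an equivalence of
symmetric monoidal categories. It is automatically exact, and acts on
$\End(\cO)=\C$ by a field automorphism. It is $\C$-linear when this
automorphism is trivial.

\begin{theorem}\label{main1}
\begin{description}
\item[(i)] As $X$ runs through all compact K\"ahler manifolds, the
categories $\Coh(X)$ fall into countably many equivalence classes.
\item[(ii)] In any family over a connected complex manifold, all very
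general fibres have equivalent categories of coherent sheaves.
\item[(iii)] For every connected compact K\"ahler manifold $X$ there is a
countable field $k\subset\C$ such that each $\sigma\in\Aut(\C/k)$ is
induced by an autoequivalence of $\Coh(X)$.
\end{description}
\end{theorem}

For projective manifolds this is the Lefschetz principle: the equations
of $X$ have finitely many coefficients, and one can apply automorphisms
of $\C$ to them. A general K\"ahler manifold has no such equations.

Elliptic curves show that the equivalences in (i) and (ii) cannot always
be $\C$-linear. Linearity comes from a dynamical condition. Write
$\Hdg(X)=\bigoplus_p H^{p,p}(X)\cap H^{2p}(X,\Q)$.

\begin{definition}\label{dense}
Let $\cX\to B$ be a family over a connected complex manifold, with
trivial monodromy on cohomology. A manifold $X$ is {\bf dense} in this
family if there is a set of points $b\in B$, contained in no proper
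analytic subset, and there are isomorphisms $X\cong X_b$ for these $b$
which all induce the same map $\Hdg(X)\to H^*(X_b,\Q)$.
\end{definition}

\begin{theorem}\label{main2}
If $X$ is dense in a family $\cX\to B$, then $\Coh(X)$ is $\C$-linearly
equivalent to $\Coh(X_b)$ for very general $b\in B$. In particular, any
two manifolds dense in the same family have $\C$-linearly equivalent
categories of coherent sheaves.
\end{theorem}

Theorems \ref{main1} and \ref{main2} are proved in Section \ref{conj}.

Verbitsky showed in \cite{V4} that the mapping class group acts
ergodically on the Teichm\"uller spaces of tori of dimension $\geq2$ and
of hyperk\"ahler manifolds with $b_2\geq4$. Theorem \ref{main2} connects
this phenomenon with the results of \cite{V1}, \cite{V2}. It applies to
tori with prescribed Hodge classes (Corollary \ref{tori}), and also gives
the following theorem. Here hyperk\"ahler means irreducible holomorphic
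symplectic, and $\rho$ is the Picard number. We call a hyperk\"ahler
manifold $X$ {\bf Picard-general} if all its Hodge classes stay Hodge in
the small deformations which preserve $\NS(X)$. The very general manifold
with a given Picard lattice has this property, and so does every K3
surface.

\begin{theorem}\label{main3}
\begin{description}
\item[(i)] Let $X,Y$ be Picard-general hyperk\"ahler manifolds with
negative definite Picard lattices and $\rho\leq b_2-5$. Suppose that they
are joined by a K\"ahler deformation in which $\NS(X)$ stays of type
$(1,1)$ and is carried onto $\NS(Y)$. Then $\Coh(X)$ and $\Coh(Y)$ are
$\C$-linearly equivalent.
\item[(ii)] Let $X$ be a Picard-general hyperk\"ahler manifold with
$\rho\leq b_2-5$, for instance a K3 surface with $\rho\leq17$. Then the
$\C$-linear equivalence class of $\Coh(X)$ determines $X$ among compact
K\"ahler manifolds if and only if $X$ is projective. Otherwise this class
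is shared by a continuum of non-isomorphic manifolds.
\item[(iii)] Two K3 surfaces with negative definite Picard lattices of
rank $\leq10$ have $\C$-linearly equivalent categories of coherent
sheaves if and only if these lattices are isometric.
\end{description}
\end{theorem}

Theorem \ref{main3} is proved in Section \ref{appl}.

The equivalences are built one sheaf and one morphism at a time, by a
transfinite back-and-forth argument. This method comes from model theory.
Following Zilber, Moosa \cite{Mo} studied the structure formed by the
analytic subsets of the powers of one compact K\"ahler manifold, and
deduced its essential saturation from Fujiki's compactness theorem for
Douady spaces \cite{Fu}. Section \ref{conj} adapts this idea, together
with the notion of stable embeddedness. No model theory is assumed.

The main difficulty is to find a substitute for Fujiki's theorem.
Without an ample bundle, a family of sheaves need not consist of
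quotients of a fixed sheaf, so the boundedness results of \cite{Fu},
\cite{To} do not suffice. We prove that the very general members of any
irreducible family of sheaves form a relatively compact set, even when
the manifold varies and the supports degenerate (Theorem \ref{compact}).
Stability plays no role. The proof reduces to direct images of adjoint
line bundles, whose positivity is controlled by the theorem of Demailly
and P\u aun \cite{DP}, and whose size is controlled by an index
computation.

Unlike the equivalences of \cite{V1}, \cite{V2}, ours depend on the
axiom of choice. We do not treat the category $D^b_{\rm coh}(X)$, except
as a tool. All complex spaces below are second countable.

\section{Bounded sequences of coherent sheaves}

\subsection{Superconnections}

\begin{definition}
Let $\cX\to B$ be a family, $b_i$ a convergent sequence in $B$, and
$X_i=X_{b_i}$. A sequence $F_i\in\Coh(X_i)$ {\bf converges} if there are
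a map $S\to B$, an $S$-flat coherent sheaf $\mathcal F$ on $\cX_S$, and a
convergent sequence $s_i\in S$ over $b_i$, with
$\mathcal F_{s_i}\cong F_i$.
\end{definition}

When looking for a convergent subsequence we may resolve the
singularities of $B$. Assume then that $B$ is a small ball and $b_i\to0$.
Choose a smooth trivialization $\cX=M\times B$ in which the sections
$\{m\}\times B$ are holomorphic. Projection identifies $T^{0,1}X_b$ with
$T^{0,1}X_0$. The operators $\db_b$ then act on a fixed algebra of
$(0,*)$-forms, and depend holomorphically on $b$.

A {\bf superconnection} on $X_b$ is a graded smooth vector bundle $E$ of
finite rank, with an operator $A$ of total degree 1 on $E$-valued
$(0,*)$-forms which satisfies $A^2=0$ and the Leibniz rule for $\db_b$.
Block proved that a superconnection on any complex manifold is locally
gauge equivalent to a complex of holomorphic bundles, and that on a
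compact manifold the homotopy category of superconnections is
$D^b_{\rm coh}$ (\cite{Bl}, Section 4).

\begin{definition}
A sequence $F_i\in D^b_{\rm coh}(X_i)$ is {\bf bounded} if every
subsequence has a further subsequence represented by superconnections
$A_i$ on a fixed bundle $E$ which converge in $C^\infty$.
\end{definition}

\begin{lemma}\label{bdd}
\begin{description}
\item[(i)] If two terms in a sequence of distinguished triangles are
bounded, so is the third.
\item[(ii)] A bounded sequence of sheaves has a convergent subsequence.
\item[(iii)] The coherent sheaves on the fibres of any family belong to
countably many flat families.
\end{description}
\end{lemma}

\pf (i) Up to a shift, the third term is the cone of a closed morphism
between the other two. Multiplying this morphism by a nonzero constant
does not change the cone, so we can make these morphisms tend to zero.

For (ii) and (iii), fix a superconnection $(E,A_\infty)$ on $X_0$. We
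shall find one flat family, and a compact subset of its base, in which
the sheaf $\mathcal H^0(A)$ occurs over $b$ for all $(b,A)$ near
$(0,A_\infty)$. This implies (ii). It implies (iii) because there are
countably many bundles $E$, and for each the space of pairs $(b,A)$ is
second countable.

We use Kuranishi's method. Consider the elliptic complex
$\mathfrak g$ of $\End E$-valued $(0,*)$-forms, with differential
$d=[A_\infty,\cdot]$ and Green operator $G$. Let $\nabla_b$ be the
$(0,1)$-part on $X_b$ of a fixed graded connection on $E$. Write
$A=A_\infty+\nabla_b-\nabla_0+\alpha$, with $\alpha\in\mathfrak g^1$. Then
\[
A^2=d\alpha+Q(b,\alpha),\qquad Q(b,\alpha)=q_0(b)+q_1(b)\alpha+\alpha^2,
\]
where $q_1(b)$ is a first order operator, and $q_0,q_1$ are holomorphic
in $b$ and vanish at $0$. Work in a Sobolev space of high order. The
implicit function theorem gives a gauge transformation $1+u$, with $u$
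small and in the image of $d^*$, after which $d^*\alpha=0$. It is smooth
by elliptic regularity. Now $A^2=0$ implies
\[ \alpha+d^*GQ(b,\alpha)=h, \]
where $h$ is the harmonic part of $\alpha$. For small $(b,h)$ this
equation has a unique small solution $\alpha(b,h)$. It is holomorphic in
$(b,h)$, and smooth by elliptic regularity. The condition $A^2=0$ defines
a finite-dimensional analytic set $S$ of pairs $(b,h)$.

Replace $S$ by a resolution. Then $A+\db_S$ is a superconnection on the
manifold $\cX_S$. Outside a nowhere dense analytic subset $S_1\subset S$
its cohomology sheaves are $S$-flat, and hence commute with restriction to
the fibres. By Hironaka's flattening theorem \cite{Hi}, the strict
transform of $\mathcal H^0$ is flat over some proper modification of $S$.
Enlarge $S_1$ so that the modification is an isomorphism outside $S_1$,
and repeat the argument for $S_1$. We obtain the required flat family over
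a space which is proper over $S$. \done

\subsection{Direct images of adjoint bundles}

We write $c(L)$ for the Chern form of a Hermitian line bundle.

\begin{theorem}\label{adjoint}
Let $\theta_i$ be K\"ahler forms on $X_i$ which converge in $C^\infty$ to
a K\"ahler form on $X_0$. Let $f_i:W_i\to X_i$ be holomorphic maps from
compact complex manifolds of bounded dimension, possibly disconnected.
Let $L_i$ be Hermitian holomorphic line bundles on $W_i$. Suppose that
$c(L_i)+f_i^*\theta_i>0$, and that the classes
\begin{equation}\label{class}
f_{i*}\bigl(\ch(K_{W_i}\otimes L_i)\td(W_i)\bigr)\in H^*(M,\R)
\end{equation}
are bounded. Then the sequence $F_i=f_{i*}(K_{W_i}\otimes L_i)$ is bounded.
\end{theorem}

The proof takes the rest of this section. We usually omit the index $i$.
All constants and bounds are independent of it.

Fix $m\in M$. Choose holomorphic coordinates $z=(z_1,\dots,z_n)$ on $X_i$
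centred at $m$, and a potential $\phi$ of $\theta$, so that
$\theta=\frac{\sqrt{-1}}{2\pi}\partial\db\phi$. We take them to be defined
near the closure of $U=\{|z|<1\}$, and to converge with $i$. We may assume
that $\phi$ is comparable with $|z|^2$. Choose a concentric ball $U'$ of
radius $<1/2$ such that
\begin{equation}\label{weight}
\sup_{U'}\phi\leq\inf_{1/2\leq|z|\leq1}\phi .
\end{equation}
Let $H$ be the Hilbert space of $L^2$ holomorphic sections of
$K_W\otimes L$ on $f^{-1}(U)$. Its norm $\|\cdot\|_U$ does not involve a
metric on $W$. Define $\|\cdot\|_{U'}$ in the same way.

\begin{lemma}\label{count}
For each constant $C_0$, the subspaces $V\subset H$ on which
$\|s\|_U\leq C_0\|s\|_{U'}$ have bounded dimension.
\end{lemma}

\pf We use approximately holomorphic line bundles, as in \cite{La}, and
a spectral gap for the Dirac operator, as in \cite{MM}. The integral
classes form a lattice in $H^2(M,\R)$. Hence for each $k\geq2$ there is a
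smooth line bundle $P$ on $M$, with a unitary connection of Chern form
$k\theta+\epsilon$, where $\epsilon$ is bounded independently of $i$ and
$k$. Give $W$ the K\"ahler metric
\[ \eta=c(L)+kf^*\theta\geq(k-1)f^*\theta. \]
In this metric $f^*\epsilon$ has norm $O(1/k)$.

Consider $\mathsf D=\db+\db^*$ on forms of type $(\dim W,q)$ with values
in $L\otimes f^*P$. The K\"ahler identities hold for any unitary
connection. They give the Bochner--Kodaira--Nakano formula
\[ \mathsf D^2=\Delta'+2\pi q+O(1/k),\qquad\Delta'\geq0, \]
where the error is a bundle endomorphism, linear in $f^*\epsilon$. For
large $k$ we have $\mathsf D^2\geq1$ on forms with $q$ odd. Therefore
$\|\mathsf Du\|\geq\|u\|$ on $(\ker\mathsf D)^\perp$, and the index theorem
gives
\begin{equation}\label{index}
\dim\ker\mathsf D=\int_M f_*\bigl(\ch(K_W\otimes L)\td(W)\bigr)\,
e^{c_1(P)}.
\end{equation}
For fixed $k$ this number is bounded.

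By the Poincar\'e lemma applied to $\epsilon$, the bundle $P|_U$ has a
section $e$ with $|e|^2=e^{-k\phi}$ and $\db e=\beta\otimes e$, where
$\beta$ is bounded independently of $k$. Take a cut-off function $\chi$
supported in $U$ and equal to 1 for $|z|\leq1/2$. For $s\in V$ put
$u=s\otimes f^*(\chi e)$. The forms $f^*\beta$ and $f^*\db\chi$ have norm
$O(k^{-1/2})$. Using \eqref{weight}, we obtain
\[
\|\mathsf Du\|^2\leq\frac Ck\Bigl(\|u\|^2+
\int_{1/2\leq|z|<1}|s|^2e^{-k\phi}\Bigr)\leq\frac Ck(1+C_0^2)\|u\|^2 .
\]
Fix $k$ so large that the last coefficient is less than 1. Then the
projection of $u$ to $\ker\mathsf D$ is nonzero whenever $s\neq0$. So
$\dim V$ is at most \eqref{index}. \done

\subsection{Koszul complexes}

Let $K(H)=H\otimes\Lambda^*\C^n$, placed in degrees $-n,\dots,0$. For
$w\in\C^n$ it has the Koszul differential
$\delta_w=\sum(z_j-w_j)\iota_j$, where $\iota_j$ is contraction with the
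covector dual to the $j$-th basis vector $e_j$.

\begin{lemma}\label{koszul}
There is $r>0$ such that, for $|w|<r$, the complex $(K(H),\delta_w)$ is
homotopy equivalent to a complex on a graded vector space $V$ of bounded
dimension. Its differential, the equivalences and the homotopies are
bounded and holomorphic in $w$.
\end{lemma}

\pf Give $W$ the metric $c(L)+2f^*\theta$. Let $\bH^q$ be the space of
$L$-valued $(\dim W,q)$-forms $u$ on $f^{-1}(U)$ with $u$ and $\db u$ in
$L^2$, with the graph norm. Our metric dominates $f^*\theta$, so
multiplication by smooth $(0,*)$-forms on $\overline U$ is bounded.

The manifold $f^{-1}(U)$ is weakly pseudoconvex, and our metric is the
Chern form of $L$ with the bounded extra weight $e^{-2\phi}$. The
H\"ormander--Demailly estimate (\cite{De}, VIII.6.1) solves $\db u=g$ with
$\|u\|\leq C\|g\|$, for every closed $g\in\bH^q$, $q\geq1$. Taking minimal
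solutions, we get a bounded contraction of the complex
\begin{equation}\label{horm}
0\to H\to\bH^0\to\bH^1\to\cdots .
\end{equation}
The same holds over any smaller ball. Put $\delta=\delta_0$. By the
homological perturbation lemma, whose series is finite here, the inclusion
of $(K(H),\delta)$ in $(K(\bH^*),\delta+\db)$ has a bounded left inverse
$\pi$ which is a chain map.

Away from $z=0$ put $\kappa=|z|^{-2}\sum\bar z_j\,e_j\wedge$ and
$\tau=\kappa(1+\db\kappa)^{-1}$. Then $[\delta+\db,\tau]=1$. Let $\chi'$ be
supported in $U'$ and equal to 1 near the origin. We have
$[\delta+\db,(1-\chi')\tau]=1-T'$, where $T'$ is multiplication by a
matrix of smooth forms supported in $U'$. Composing with $\pi$, we obtain
operators $h,T$ on $K(H)$ such that
\[
1=\delta h+h\delta+T,\qquad\|h\|\leq C,\qquad\|Tx\|\leq C\|x\|_{U'} .
\]
Let $V$ be the spectral subspace of $\delta\delta^*+\delta^*\delta$ for
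the interval $[0,\lambda]$, where $\lambda=(4C)^{-2}$. For $x\in V$,
\[
\|x\|^2=\langle hx,\delta^*x\rangle+\langle h\delta x,x\rangle
+\langle Tx,x\rangle\leq\tfrac12\|x\|^2+C\|x\|_{U'}\|x\| .
\]
Lemma \ref{count}, applied to $2^n$ disjoint copies of $W$, bounds
$\dim V$. The complex $K(H)$ is the direct sum of the subcomplexes $V$ and
$V^\perp$, and the latter has a contraction of norm $\leq\lambda^{-1/2}$.
Apply the perturbation lemma to $\delta_w-\delta$. Its series converge for
$w$ in a fixed ball. This proves Lemma \ref{koszul}. \done

Let $\hat\cO$ be the sheaf on $M$ of locally bounded sequences $(g_i)$,
where $g_i$ is holomorphic on $X_i$. Define $\hat\cO(H)$ in the same way,
using functions with values in the spaces $H=H_i$. Let $\hat F$ be the
$\hat\cO$-module of sequences of sections of $F_i$ with locally bounded
$L^2$ norms.

\begin{lemma}\label{perfect}
After passing to a subsequence, $\hat F$ has locally on $M$ a finite
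resolution by free $\hat\cO$-modules of finite rank.
\end{lemma}

\pf Write $w$ for the coordinate of the argument of a section $\xi$ of
$\hat\cO(H)$. Setting $w=z$ defines an $\hat\cO$-linear map
$\hat\cO(H)\to\hat F$ near $m$. We claim that
$(K(\hat\cO(H)),\delta_w)$ is a resolution of $\hat F$.

Fix a point $y$, with coordinate $w_0$. Let $\mathcal L^q$ be the space of
germs at $y$ of bounded sequences of forms of the kind used to define
$\bH^q$. By \eqref{horm}, $\hat\cO(\bH^*)_y$ resolves $\hat\cO(H)_y$, and
$\mathcal L^*$ resolves $\hat F_y$. It suffices to show that
$K(\hat\cO(\bH^q)_y)$ resolves $\mathcal L^q$.

Restrict an element of $\hat\cO(\bH^q)_y$ to its germ along $z=w_0$. By
means of cut-off functions, we obtain in this way all germs at $z=w=w_0$
of bounded sequences of forms which are holomorphic in $w$. Call this
space $\mathcal N$. An element of the kernel vanishes for
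$|z-w_0|<\epsilon$, for some $\epsilon>0$. The Koszul complex of the kernel
is therefore contracted by
\[ \sum_j\frac{\bar z_j-\bar w_{0j}}{\langle z-w,z-w_0\rangle}\,e_j\wedge . \]
By the Cauchy estimates, $\mathcal N$ consists of the convergent power
series in $w-z$ with coefficients in $\mathcal L^q$. Thus $w-z$ is a
regular sequence on $\mathcal N$, with quotient $\mathcal L^q$. This proves
the claim.

By Lemma \ref{koszul}, $\hat\cO(V)$ also resolves $\hat F$ near $m$. Cover
$M$ by finitely many such neighbourhoods, and pass to a subsequence on
which the graded dimensions of the spaces $V$ are constant. \done

Return to the proof of Theorem \ref{adjoint}. We glue the resolutions by
Block's method, applied to bounded sequences. Let $\cA^q$ be the sheaf of
sequences of smooth $(0,q)$-forms on $X_i$ which are locally bounded in
$C^\infty$, and let $R^q$ be its space of global sections. Then $\cA^0$ is
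a soft sheaf of rings, and each $R^q$ is a finitely generated projective
$R^0$-module.

Take a finite flat resolution $\mathcal P\to\hat F$. By Lemma
\ref{perfect}, $\mathcal P\otimes_{\hat\cO}\cA^0$ is a perfect complex.
For a soft sheaf of rings on a compact space, global sections give an
exact equivalence of module categories which preserves perfect complexes
(\cite{SGA}, II.2.3). So there is a quasi-isomorphism
\[ E\to N:=\Gamma(M,\mathcal P\otimes\cA^0), \]
with $E$ a finite complex of finitely generated projective $R^0$-modules.
The module $N\otimes_{R^0}R^*$ carries the flat superconnection
$d_{\mathcal P}+\db$. Theorem 3.2.7 of \cite{Bl} holds for any differential
graded algebra $R^*$ which is flat over $R^0$. It provides a flat
superconnection on $E$, and an extension of $E\to N$ to a closed morphism.

Multiply by the idempotent of $\hat\cO$ which selects the index $i$. We
obtain a superconnection $E_i$ on $X_i$ which, by the Dolbeault lemma,
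represents $F_i$. The $E_i$ are images of a $C^\infty$-bounded sequence of
projectors of fixed size, and the superconnections have $C^\infty$-bounded
coefficients. Along a subsequence all of these converge, and projection
identifies the $E_i$ with the limit bundle. The argument applies to every
subsequence of $F_i$. This proves Theorem \ref{adjoint}. \done

\section{Moduli of diagrams}

\begin{definition}
A {\bf marking} of a connected compact K\"ahler manifold $X$ is a list
$a_1,\dots,a_r$ of linearly independent homogeneous elements of $\Hdg(X)$.
It is {\bf full} if it is a basis.

A {\bf shape} is a set consisting of vertices, arrows and scalars. Each
arrow has a list of source vertices $v_1,\dots,v_p$, $p\geq0$, and a target
vertex $v$. A {\bf diagram} of this shape consists of a marked manifold
$X$, a sheaf $F_v\in\Coh(X)$ for each vertex, a point of
\[ \PP\bigl(\Hom(F_{v_1}\otimes\dots\otimes F_{v_p},F_v)\oplus\C\bigr) \]
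for each arrow, and a point of $\PP^1$ for each scalar. We identify a
morphism $\varphi$ with $[\varphi:1]$. For a finite shape $I$, let $\gM_I$
be the set of isomorphism classes of diagrams of shape $I$.
\end{definition}

The manifold is part of the data, and isomorphisms preserve the marking.
Thus $\gM_\emptyset$ is the set of all marked manifolds. It is usually not
a complex space, and we work with charts, as for a stack. We use the
following facts from deformation theory.

\begin{description}
\item[(a)] Every compact K\"ahler manifold is a fibre of a family
$\cX\to B$ which, at each point of $B$, is the product of a Kuranishi family
and a polydisc. This is Kuranishi's theorem, together with openness of
versality (\cite{Bi}, \cite{F1}).
\item[(b)] For such a family there are a map $T_B\to B$ and a flat family
of sheaves over $T_B$ which contains every coherent sheaf on every $X_b$.
At each point it is the product of a semi-universal deformation, relative
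to $B$, and a polydisc (\cite{ST}, \cite{F1}; see also \cite{FL}). By
Lemma \ref{bdd} (iii), we can take $T_B$ second countable.
\item[(c)] If $\mathcal F,\cG$ are coherent on $\cX_S$ and $\cG$ is $S$-flat,
then $S'\mapsto\Hom(\mathcal F_{S'},\cG_{S'})$ is represented by a linear
space over $S$ (\cite{F2}).
\end{description}

A {\bf chart} for $\gM_\emptyset$ is a family as in (a), with a marking of
one fibre extended to flat sections. These need not be Hodge on the other
fibres. Suppose that $S$ is a chart for $\gM_I$ lying over $B$, and that
$I'$ is obtained from $I$ by adding one element. We define a chart $T\to S$
for $\gM_{I'}$ as follows. For a vertex, $T=S\times_BT_B$. For an arrow,
$T$ is the projective completion of the linear space in (c). For a scalar,
$T=S\times\PP^1$.

Every analytic family of diagrams is locally induced from any chart which
contains its central member. Two charts with isomorphic members become
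isomorphic near these members, together with their families, after
multiplication by polydiscs. We call such isomorphisms {\bf transitions}.
They are constructed by induction on the shape, so they can be chosen
compatibly with the maps $T\to S$. Countably many charts cover $\gM_I$.
Indeed, there are countably many compact smooth manifolds, and on each the
space of complex structures is second countable.

\begin{definition}
For $Z\subset\gM_I$ and a chart $S$, let $Z_S$ be the set of points of $S$
which represent elements of $Z$. We call $Z$ {\bf closed} if every $Z_S$
is a closed analytic subset. A subset of a closed set $Z$ is {\bf meagre}
if it is meagre in every $Z_S$.
\end{definition}

The set $\gM_I$ is closed, since Hodge loci are analytic. A closed set
pulls back to an analytic set in any family. Closed sets are stable under
arbitrary intersections, and under preimages by the maps which forget
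part of a shape.

Let $Z$ be closed. Two irreducible components of the sets $Z_S$ are
{\bf linked} if some of their local branches correspond under a
transition. This generates an equivalence relation. The union of each class
is invariant under transitions, so it defines a closed set, which we call
a {\bf component} of $Z$. There are countably many components. We call $Z$
{\bf irreducible} if it has exactly one. If a closed subset of $Z$ contains
a component of $Z_S$, it contains all linked components. Hence a proper
closed subset of an irreducible $Z$ is nowhere dense in every $Z_S$.

An irreducible closed set is {\bf full} if it contains a fully marked
diagram. In that case the very general point of every $Z_S$ is fully
marked. Indeed, on each component of $Z_S$ the number $\dim\Hdg$ attains
its minimum at very general points, and this minimum is the same for
linked components.

\section{Images of closed sets}

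\subsection{Transport of K\"ahler classes}

The theorem of Demailly and P\u aun \cite{DP} says that the K\"ahler cone
of a compact K\"ahler manifold is a connected component of
\begin{equation}\label{cone}
\Bigl\{\alpha\in H^{1,1}_\R\ \Big|\ \int_Y\alpha^{\dim Y}>0
\text{ for all irreducible subvarieties }Y\Bigr\}.
\end{equation}
We also use the following consequence of Bishop's theorem (\cite{Fu};
\cite{DP}, Section 5). In a family, the effective cycles in the fibres with
a given flat cohomology class form a space which is proper over the base.
So the locus where a flat class is effective is analytic. In particular,
for each rational vector $(q_j)$, the marked manifolds on which
$\sum q_ja_j$ is effective form a closed subset of $\gM_\emptyset$.

Let $\gB\subset\gM_\emptyset$ be full and irreducible. Call $X\in\gB$
{\bf general} if it is fully marked, and lies only in those of the above
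effectivity loci which contain $\gB$. Very general points of each chart
of $\gB$ are general. For $\omega\in H^2(X,\R)$, put
\[ \nu(\omega)=\Bigl(\int_Xa_1e^\omega,\dots,\int_Xa_re^\omega\Bigr). \]
The next lemma follows the argument of \cite{DP}, Section 5.

\begin{lemma}\label{transport}
Let $\omega_0$ be a K\"ahler class on one general member of $\gB$. Let $K$
be a compact subset of a chart $B$. Then each general $X_b\in\gB$, $b\in K$,
has a K\"ahler class $\omega_b$ with $\nu(\omega_b)=\nu(\omega_0)$, and
these classes can be chosen in a bounded set.
\end{lemma}

\pf Let $C$ be a resolution of a component of $\gB_B$, for any chart $B$.
The points of $C$ which are not general lie in countably many submanifolds
of real codimension $\geq2$. Thus two general points of a coordinate ball
are joined by two segments consisting of general points. Consequently, the
general points of a compact subset of $C$ are joined to a fixed general
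point by such broken lines, of bounded length, within a compact set.

Along these paths, transport a class $\omega$ by the projection of the
Gauss--Manin connection to $H^{1,1}_\R$. The resulting classes are bounded.
The derivative of $\omega$ has type $(2,0)+(0,2)$, and the $a_j$ are flat
Hodge classes. So $\nu(\omega)$ is constant. The effective classes are the
same combinations of the $a_j$ at all general points. Hence the transport
preserves the sets \eqref{cone}. A K\"ahler class stays K\"ahler under a
short transport, so the component of \eqref{cone} which is the K\"ahler cone
is preserved as well.

We have shown that if one general point of $C$ has a K\"ahler class with
the prescribed value of $\nu$, then all do, with local bounds. Linked
components have general members in common, so this holds for every $C$.
Finally, $K$ meets only finitely many components of $\gB_B$. \done

\subsection{Compactness of very general sheaves}

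\begin{theorem}\label{compact}
Let $Z\subset\gM_I$ be full and irreducible, and let $v\in I$ be a vertex.
There is a subset $Z^*\subset Z$ with meagre complement which has the
following property. For every chart $B$ of $\gM_\emptyset$ and every compact
$K\subset B$, there is a compact $K'\subset T_B$ such that, for each
diagram in $Z^*$ on $X_b$ with $b\in K$, the sheaf $F_v$ occurs at a point
of $K'$ over $b$.
\end{theorem}

\pf Let $\gB$ be the smallest closed subset of $\gM_\emptyset$ containing
the image of $Z$. The preimages of its components cover $Z$. By Baire's
theorem one of them is $Z$, so $\gB$ is irreducible. It is also full.
An effectivity locus which does not contain $\gB$ has nowhere dense
preimage in $Z$. Hence very general points of $Z$ lie over general points
of $\gB$.

We shall work on all charts $S$ at once, over dense open sets
$S^\circ\subset Z_S$. Initially $S^\circ$ is the smooth locus of the
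reduced space $Z_S$. A construction over the $S^\circ$ is {\bf natural} if
it is compatible with transitions. Since $Z$ is irreducible, a natural
analytic subset which misses one point is nowhere dense in every
$S^\circ$. To {\bf shrink} means to remove such a subset. Likewise, a
natural locally constant function has a single value.

Call a natural coherent sheaf $\cG$ on the spaces $\cX_{S^\circ}$
{\bf tame} if the following holds after excluding meagre subsets of the
$S^\circ$. Suppose we are given points $s_i$ of the $S^\circ$, a ball
mapping to a chart $B$, a sequence $b_i\to0$ in this ball, and isomorphisms
of marked manifolds $X_{s_i}\cong X_{b_i}$. Then the sheaves $\cG_{s_i}$
form a bounded sequence.

\begin{claim}\label{tame1}
Let $f:\cW\to\cX_{S^\circ}$ be a natural proper map, with $\cW$ smooth over
$S^\circ$, and let $L$ be a natural $f$-ample line bundle. Then
$f_*(K_{\cW/S^\circ}\otimes L)$ is tame.
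\end{claim}

\pf After shrinking, this direct image commutes with restriction to fibres.
At fully marked points the class \eqref{class} is a combination of the
$a_j$. Its coefficients are natural and locally constant, hence constant.
It remains to find the forms $\theta_i$ of Theorem \ref{adjoint}.

Each $W_s$ is projective over $X_s$, and hence K\"ahler. Let $s$ be fully
marked, and let $Y$ be a nonzero effective $p$-cycle on $W_s$. Express the
Hodge classes
\[ f_*\bigl([Y]\,c_1(L)^l\bigr),\qquad0\leq l\leq p, \]
in the basis $a_j$. Let $\Sigma_s$ be the set of arrays of coefficients
obtained from all $p$ and $Y$. Over a ball in $S^\circ$, the set of
effective classes on $W_s$ is the same for all very general $s$. By
connectedness and linking, $\Sigma_s$ is the same for very general $s$ in
all the charts.

Fix one such point $s_0$. Choose a K\"ahler class $\omega_0$ on $X_{s_0}$
with $c_1(L)+f^*\omega_0$ K\"ahler. Let $s$ be another such point, and
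$\omega$ a K\"ahler class on $X_s$ with $\nu(\omega)=\nu(\omega_0)$. The
numbers
\[ \int_Y\bigl(c_1(L)+tf^*\omega\bigr)^p \]
are determined by $\Sigma_s$, $\nu(\omega)$ and $t$. They are therefore
positive for all $t\geq1$. For large $t$ the class $c_1(L)+tf^*\omega$ is
K\"ahler. By the Demailly--P\u aun theorem, it is K\"ahler for $t=1$.

Lemma \ref{transport} provides a bounded sequence of such classes
$\omega_i$ on $X_{b_i}$. Take a smooth family of K\"ahler forms on the
fibres, and multiply it by a large constant. We obtain convergent forms
$\theta_i$ such that $[\theta_i]-\omega_i$ is K\"ahler. Then
$c_1(L)+f^*[\theta_i]$ is K\"ahler. By the $\partial\db$-lemma, $L$ has a
metric on $W_{s_i}$ with $c(L)+f^*\theta_i>0$. Theorem \ref{adjoint}
now gives Claim \ref{tame1}. \done

\begin{claim}\label{tame2}
Every natural coherent sheaf $\cG$ is tame.
\end{claim}

\pf By generic flatness and Lemma \ref{bdd} (i), if two terms of a natural
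short exact sequence are tame, so is the third. We use induction on the
dimension $d$ of the support of a general fibre of $\cG$, starting with
the zero sheaf.

Let $\cY$ be the reduced support of $\cG$. After shrinking, its fibres have
dimension $\leq d$. A nowhere dense analytic subset of $\cY$ then has general
fibres of dimension $<d$. Some power of the ideal of $\cY$ kills $\cG$
near one fibre, and hence everywhere after shrinking. Filtering by the
powers of this ideal, we may assume that $\cG$ is an $\cO_\cY$-module.

We use resolution and principalization which are functorial for smooth
morphisms (\cite{BM}, \cite{Wl}). Resolve $\cY$, and on each connected
component principalize the first nonzero Fitting ideal of the pullback of
$\cG$. We get a natural modification $\mu:\cY'\to\cY$, with $\cY'$ smooth
and $E=\mu^*\cG/\text{torsion}$ locally free. Remove from $S^\circ$ the images
of all components of the centres which are not dominant. Every remaining
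blow-up occurs over each point, so $\mu$ is a finite and natural sequence
of blow-ups.

Let $D$ be a combination of the total transforms of their exceptional
divisors, with positive constant coefficients, such that $\cO(-D)$ is
$\mu$-ample near one fibre. Let $\pi:\cW=\PP(E)\to\cY'$ be the bundle of
rank one quotients. Put $f=\mu\pi$ and
\[ L=K_{\cW/S^\circ}^{-1}\otimes\cO(1)\otimes\pi^*\cO(-mD). \]
After shrinking, $\cW$ is smooth over $S^\circ$. The bundle $L$ is
$\pi$-ample, so for large $m$ some power of $L$ is $f$-very ample near one
fibre. After shrinking, this holds everywhere. By Claim \ref{tame1}, the
sheaf
\[ f_*(K_{\cW/S^\circ}\otimes L)=\mu_*(E(-mD)) \]
is tame. The kernels and cokernels of
$\cG\to\mu_*E\leftarrow\mu_*(E(-mD))$ have nowhere dense support in $\cY$.
They are tame by induction. Hence $\mu_*E$ and $\cG$ are tame. \done

Apply Claim \ref{tame2} to the family of sheaves $F_v$. Let $Z^*$ consist of
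the classes of the points which were not excluded. Exhaust $T_B$ by the
interiors of compact sets $K'_i$. If no $K'_i$ has the required property,
we get a sequence of sheaves on fibres over $K$, the $i$-th of which does not
occur in $K'_i$. By tameness and Lemma \ref{bdd} (ii), a subsequence
converges. The corresponding flat family is locally induced from $T_B$, so
almost all of this subsequence occurs in one compact set. This
contradiction proves Theorem \ref{compact}. \done

\subsection{A proper mapping theorem}

In this subsection $I'$ is obtained from $I$ by adding one element,
$p:\gM_{I'}\to\gM_I$ is the forgetful map, and $T\to S$ is the
corresponding map of charts. We use Kuhlmann's theorem (\cite{Ku};
\cite{BaM}, Section I.2). A holomorphic map $g:A\to S$ has closed analytic
image, provided that each point of $S$ has a neighbourhood $V$ for which
$g(A)\cap V$ lies in the image of a compact subset of $A$.

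\begin{theorem}\label{image}
If $Z'\subset\gM_{I'}$ is full and irreducible, then $Z=p(Z')$ is closed.
\end{theorem}

\pf The set $Z_S$ is the image of $Z'_T$. For an arrow or a scalar, the
map $T\to S$ is proper, and Remmert's theorem applies. For a vertex, let
$V\subset S$ be open and relatively compact. Apply Theorem \ref{compact} to
$Z'$ and to the image of $\overline V$ in $B$. Each point of $Z'^*$ over $V$
has the same image in $S$ as some point of the compact set
$Z'_T\cap(\overline V\times_BK')$. Since $Z'^*$ is dense in $Z'_T$, the
image of this compact set contains $Z_S\cap V$. Kuhlmann's theorem
finishes the proof. \done

\begin{lemma}\label{fibres}
In the situation of Theorem \ref{image}, the following hold.
\begin{description}
\item[(i)] The preimage of a meagre subset of $Z$ is meagre in $Z'$.
\item[(ii)] For each closed $Z''\subsetneq Z'$ there is a closed set
$D(Z',Z'')\subset Z''$, with meagre image in $Z$, such that $Z''_T\cap T_s$ is
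nowhere dense in $Z'_T\cap T_s$ whenever $s$ is outside this image.
\end{description}
\end{lemma}

\pf (i) Call a component of $Z'_T$ dominant if its map to $Z_S$ is open on
a dense open subset. The other components have meagre image, so a dominant
one exists. Transitions can be chosen compatibly with $T\to S$. Hence the
dominant components define a closed subset of $Z'$, which must be all of
$Z'$. This gives (i).

(ii) For a component $C$ of $Z'_T$, let $d_C$ be the generic fibre dimension
of $C\to S$. Let $D_C$ be the set of points at which the fibre of
$C\cap Z''_T\to S$ has dimension $\geq d_C$. It is analytic by
semicontinuity. The union of the $D_C$ is invariant under transitions, and
defines $D(Z',Z'')$. All fibres of $D_C\to S$ have dimension $\geq d_C$ at
every point, and $\dim D_C<\dim C$. So the image of $D_C$ is a countable
union of manifolds of dimension less than the generic rank of $C\to S$.
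It is therefore meagre in $Z_S$. Every component of a fibre of $C\to S$ has
dimension $\geq d_C$. If it lies in $Z''_T$, then it lies in $D_C$. \done

\section{Conjugate diagrams}\label{conj}

\subsection{The extension property}

Fix a countable collection $\cC$ of closed subsets of the sets $\gM_I$, as
follows. We start with the $\gM_I$ themselves, the sets defined by
equations over $\Q$ in the scalars, and the sets defined by the following
conditions on arrows, written in homogeneous form:
\begin{itemize}
\item an arrow $[\varphi:t]$ has $t=0$, or is an identity morphism;
\item an arrow is obtained from others by permuting sources (possibly
trivially), by addition, by substitution, or by multiplication by a scalar.
\end{itemize}
We close this collection under finite intersections, relabelling of shapes,
forgetful preimages, passage to full components, the images of Theorem
\ref{image}, and the operation $D$ of Lemma \ref{fibres}. It remains
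countable.

From now on all diagrams are fully marked. For $x\in\gM_I$ there is a
smallest member $\loc(x)$ of $\cC$ containing $x$, and it is full and
irreducible. Indeed, among the irreducible members containing $x$, take
one of least local dimension at $x$ in a fixed chart. A proper closed subset
has smaller local dimension, so this member is contained in all others
which contain $x$. Theorem \ref{image} gives
\begin{equation}\label{locs}
p(\loc(x))=\loc(p(x)).
\end{equation}

\begin{definition}
Two diagrams $x,y$ of the same shape $Q$, possibly infinite, are
{\bf conjugate} if $\loc(x|_I)=\loc(y|_I)$ for all finite subshapes
$I\subset Q$. We write $x\sim y$. A shape or a set is {\bf small} if its
cardinality is less than that of $\C$.
\end{definition}

\begin{proposition}\label{extend}
Let $x\sim y$ have small shape $Q$, and let $x'$ extend $x$ by one element
$e$. Then $y$ has an extension $y'\sim x'$.
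\end{proposition}

\pf Let $I$ run through the finite subshapes of $Q$. If $e$ is an arrow, we
require $I$ to contain its vertices. Put $Z'_I=\loc(x'|_{I\cup e})$.

Let $\Omega$ be the space of possible values of $e$ for $y$. For an arrow
or a scalar it is a projective space. For a vertex it is the fibre of
$T_B\to B$ at a point $b$ which represents the marked manifold of $y$. The
sets
\[ \Omega_I=\{u\in\Omega\mid(y|_I,u)\in Z'_I\} \]
are analytic, and decrease as $I$ grows. They are nonempty by \eqref{locs}.

We first show that all $\Omega_I$ meet one compact set. This needs proof
only for a vertex. Apply Theorem \ref{compact} to $Z'_\emptyset$ and to a
compact neighbourhood of $b$, obtaining $K'\subset T_B$. The map
$Z'_I\to Z'_\emptyset$ is a composition of surjections of the form
\eqref{locs}. By Lemma \ref{fibres} (i), the preimage of $Z'^*_\emptyset$ is
dense in $Z'_I$. In a chart $S\times_BT_B$, approximate a point of $Z'_I$
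over $y|_I$ by points of this preimage. Without changing the diagrams or
the points of $S$, we can take their last coordinates in $K'$. A limit point
belongs to $\Omega_I\cap K'$.

It follows that the $\Omega_I$ have a common point $u_0$. Choose $I_0$ so
that $\dim_{u_0}\Omega_{I_0}$ is minimal, and then so that the number of
irreducible components of this dimension through $u_0$ is minimal. Any such
component $C$ is a component of $\Omega_I$ for all $I\supset I_0$.

Let $I\supset I_0$, and let $Z''\subsetneq Z'_I$ belong to $\cC$. Then $y|_I$
is not in the image of $D(Z'_I,Z'')$. Otherwise it would be in the image of a
full component of that set. This image belongs to $\cC$ and is meagre in
$p(Z'_I)=\loc(y|_I)$, which is impossible. By Lemma \ref{fibres} (ii), the
condition $(y|_I,u)\in Z''$ defines a nowhere dense analytic subset of $C$.

The set of pairs $(I,Z'')$ is small. A polydisc is not the union of a small
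set of proper analytic subsets. Indeed, each subset contains only countably
many slices $z_1=\text{const}$, so some slice lies in none of them, and we
can use induction on the dimension. Thus there is a point $u\in C$ outside
all our subsets. For $y'=(y,u)$ we have $\loc(y'|_{I\cup e})=Z'_I$ for all
$I\supset I_0$. This proves Proposition \ref{extend}. \done

\subsection{Control of the scalars}

For $k\subset\C$ and $\sigma\in\Aut(\C)$, let $(x,\sigma k)$ be the diagram
obtained by adding to $x$ one scalar for each $c\in k$, with value
$\sigma(c)$. We say that $x$ and $y$ are {\bf $\sigma$-conjugate} if
$(x,\C)\sim(y,\sigma\C)$.

\begin{lemma}\label{scalars}
Let $x$ have small shape $Q$. There is a field $k\subset\C$, of cardinality
at most $|Q|+\aleph_0$, such that $(x,k)\sim(y,\sigma k)$ implies that $x$
and $y$ are $\sigma$-conjugate.
\end{lemma}

\pf Let $I\subset Q$ be finite, and let $Z\in\cC$ have shape $I$ with $m$
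extra scalars. By Chow's theorem, the set
\[ Z(x)=\{c\in\C^m\mid(x|_I,c)\in Z\} \]
is algebraic. Choose an algebraically closed field $k$ of the stated size
over which all the sets $Z(x)$ are defined. We must show that
$\sigma Z(x)=Z(y)$.

The $k$-points of $Z(x)$ are Zariski dense in it, and $\sigma$ maps them to
the algebraic set $Z(y)$. So $\sigma Z(x)\subset Z(y)$. Conversely, let
$c\in Z(y)$. Proposition \ref{extend} gives $c'\in\C^m$ with
$(x,k,c')\sim(y,\sigma k,c)$. Then $c'\in Z(x)$. Since $\cC$ contains the
equations over $\Q$, the points $\sigma c'$ and $c$ satisfy the same
polynomial equations over $\sigma k$. The set $\sigma Z(x)$ is defined over
$\sigma k$, and hence contains $c$. \done

\begin{theorem}\label{equiv}
If fully marked manifolds $X,Y$ are conjugate, then $\Coh(X)\cong\Coh(Y)$.
If they are $\sigma$-conjugate, there is an equivalence which acts on the
scalars by $\sigma$.
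\end{theorem}

\pf Proposition \ref{extend} also holds for $\sigma$-conjugacy. Indeed, take
the field $k$ of Lemma \ref{scalars} for the extended diagram $x'$, and apply
the proposition to $(x,k)\sim(y,\sigma k)$.

By Lemma \ref{bdd} (iii), each of $X,Y$ has at most $|\C|$ isomorphism classes
of coherent sheaves. We construct an increasing chain of conjugate, or
$\sigma$-conjugate, diagrams on $X$ and $Y$, indexed by the ordinals less than
$|\C|$. At a limit stage we take the union. At a successor stage we add, on
one of the two sides, a sheaf or a morphism with sources and target already
present. We then extend the other side, which is possible because the shape
is still small. The usual pairing of ordinals ensures that every sheaf and
every such morphism, on either side, is eventually added.

Let $x,y$ be the resulting diagrams. Every sheaf on $X$ is isomorphic to some
$x(v)$, and every sheaf on $Y$ to some $y(v)$. For any vertices, the rule
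$x(e)\mapsto y(e)$ is a bijection
\[
\Hom\bigl(x(v_1)\otimes\dots\otimes x(v_p),x(v)\bigr)\to
\Hom\bigl(y(v_1)\otimes\dots\otimes y(v_p),y(v)\bigr),
\]
because equality of arrows and the condition $t=0$ belong to $\cC$. For the
same reason these bijections preserve identities, sums, substitutions and
permutations. The case $p=1$ gives an equivalence of categories. The other
cases identify the tensor products and the units, with their constraints,
by the universal property. In the $\sigma$-conjugate case, multiplication by
$c$ goes to multiplication by $\sigma(c)$. \done

\noindent{\bf Proof of Theorem \ref{main1}:}
(i) It is enough to consider connected $X$. Choose a full marking. By
Theorem \ref{equiv}, the class of $\Coh(X)$ is determined by $\loc(X)$, which
belongs to the countable set $\cC$.

(ii) Pass to the universal cover of the base, and mark the family by a basis
of the flat classes which are everywhere Hodge. A very general fibre is fully
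marked, and lies only in those members of $\cC$ which contain all the fibres.
Hence very general fibres are conjugate.

(iii) Take the field $k$ of Lemma \ref{scalars} for $x=X$. If $\sigma$ fixes
$k$, then $X$ is $\sigma$-conjugate to itself. \done

\noindent{\bf Proof of Theorem \ref{main2}:}
Choose a full marking of $X$. Let $O\subset B$ be the set of points in
Definition \ref{dense}. The common image of the marking is Hodge on $O$, hence
on all of $B$. It marks the family, fully at very general points.

Let $k$ be the countable field of Lemma \ref{scalars} for $X$. For $c\in k^m$
and $Z\in\cC$ of the corresponding shape, the set
$\{b\mid(X_b,c)\in Z\}$ is analytic. If $(X,c)\in Z$, it contains $O$, and
therefore equals $B$. Otherwise it is disjoint from $O$, and is a proper
subset. So $(X,k)\sim(X_b,k)$ for very general $b$. Apply Lemma
\ref{scalars} and Theorem \ref{equiv} with $\sigma$ trivial. \done

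\section{Moduli of tori and hyperk\"ahler manifolds}\label{appl}

\subsection{Tori with Hodge classes}

Let $G\subset SL(2n)$ be a connected, almost $\Q$-simple group, such that
$G(\R)$ has no compact factors. Let $J$ be a complex structure on $\R^{2n}$
which belongs to the Lie algebra of $G(\R)$. Its $G(\R)^0$-conjugacy class
$\mathcal D$ is a complex manifold, and carries a family of complex structures
on $\R^{2n}/\Z^{2n}$.

\begin{corollary}\label{tori}
If the centralizer of $J$ in $G(\R)$ is non-compact, then the very general
tori in $\mathcal D$ have $\C$-linearly equivalent categories of coherent
sheaves.
\end{corollary}

\pf The Hodge classes of a very general member form a rational
representation of $G$ on which $J$ acts by zero. Since $G$ is almost
$\Q$-simple, this representation is trivial. By Moore's theorem \cite{Moo},
the irreducible lattice $G(\Z)\cap G(\R)^0$ acts ergodically on the quotient
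of $G(\R)^0$ by any closed non-compact subgroup. Hence almost all its orbits
on $\mathcal D$ are dense, and Theorem \ref{main2} applies. \done

For $G=SL(2n)$, $n\geq2$, we recover the theorem of \cite{V1}, \cite{V2} for
very general tori, though not the explicit genericity conditions given there.
The corollary also covers tori with an indefinite polarization
($G=Sp(2n)$), and the Weil tori of \cite{Vo}
($G=\operatorname{Res}_{\Q(\sqrt{-1})/\Q}SL(n)$, $n$ even).

\subsection{Periods of hyperk\"ahler manifolds}

Let $X$ be hyperk\"ahler, and let $\Lambda=H^2(X,\Z)$, with the
Beauville--Bogomolov form $q$ of signature $(3,b_2-3)$. We use the following
known facts.

\begin{description}
\item[(a)] The Kuranishi space is an open subset of the period domain of
oriented positive planes in $\Lambda_\R$. The manifold is projective if and
only if $\NS(X)$ contains a positive vector (\cite{Hu}).
\item[(b)] A class in the positive cone is K\"ahler if and only if it is
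positive on all rational curves (\cite{Bo}). This depends only on its
pairing with $\NS(X)$.
\item[(c)] The monodromy group has finite index in $O(\Lambda)$. A parallel
transport Hodge isometry which takes some K\"ahler class to a K\"ahler class is
induced by an isomorphism (\cite{V3}, \cite{Ma}; see also \cite{BL}).
\item[(d)] The Lie algebra generated by the Lefschetz operators and their
duals contains $\mathfrak{so}(\Lambda_\R)=\bigwedge^2\Lambda_\R$, which acts on
$H^*(X,\R)$ by derivations. The Hodge decomposition with period plane
$\langle x,y\rangle$ is the eigenspace decomposition of $x\wedge y$ in each
degree (\cite{LL}, \cite{V3}).
\item[(e)] Consider a lattice of signature $(3,m)$, $m\geq2$, and an
arithmetic group acting on its period domain. The orbit of a plane without
nonzero rational vectors is dense. If the plane contains exactly one rational
line, the orbit closure is a union of totally real submanifolds of maximal
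dimension (the erratum to \cite{V4}; \cite{BL}).
\end{description}

Let $N\subset\Lambda$ be a primitive negative semi-definite sublattice. In a
Kuranishi space, let $B$ be a small ball in the locus where $N$ has type
$(1,1)$. Its very general member is Picard-general, with Picard lattice $N$.
Transport a K\"ahler class from the centre along the rays, as in Lemma
\ref{transport}. For small $B$ we get a continuous family of K\"ahler classes
$\omega_b$ whose pairing with $N$ is constant.

\begin{proposition}\label{hk}
Let $X$ be a Picard-general member of $B$ with $\NS(X)=N$, and let $\varpi$
span $H^{2,0}(X)$.
\begin{description}
\item[(i)] If $N$ is negative definite and $\operatorname{rk}N^\perp\geq5$,
then $X$ is dense in the family over $B$.
\item[(ii)] If $N$ has radical $\Z e\neq0$ and
$\operatorname{rk}N^\perp\geq4$, then $X$ is dense in the family over a small
disc of periods $\varpi+te$.
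\end{description}
\end{proposition}

\pf Let $G\subset SO(\Lambda_\R)$ be the connected group with Lie algebra
$\bigwedge^2N^\perp_\R$, and $\Gamma$ its intersection with the monodromy
group. Both fix $N$ pointwise. Suppose that $\gamma\in\Gamma$ takes the period
of $X$ to that of $X_b$, $b\in B$. Then $\NS(X_b)=N$. Let $\omega$ be the
chosen K\"ahler class on $X$. Since $G$ is connected, $\gamma\omega$ lies in the
positive cone of $X_b$. It has the same pairing with $N$ as $\omega_b$, so it is
K\"ahler by (b). By (c), $\gamma$ is induced by an isomorphism $g:X\to X_b$.

We claim that there are finitely many possibilities for $g_*$ on $\Hdg(X)$.
The bivectors of the period planes in $B$ span $\bigwedge^2N^\perp_\R$. Since
$X$ is Picard-general, (d) lifts $\gamma$ to an algebra automorphism
$\tilde\gamma$ of $H^*(X,\R)$ which fixes $\Hdg(X)$ pointwise. The space
$g_*\Hdg(X)=\Hdg(X_b)$ contains $\Hdg(X)$, and so equals it. Hence
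$u=\tilde\gamma^{-1}g_*$ agrees with $g_*$ on $\Hdg(X)$. The algebra
automorphism $u$ is trivial on $H^2$. It therefore commutes with the Lie algebra
in (d), and preserves the positive definite Hodge--Riemann form of $X$. On
$\Hdg(X)$ it also preserves the integral lattice. This proves the claim.

It now suffices to show that the part of the $\Gamma$-orbit which lies in the
base is contained in no proper analytic subset. In case (i), $\Gamma$ is an
arithmetic subgroup of $SO(N^\perp_\R)$. The period plane is not rational,
because $\NS(X)=N$. So (e) applies.

In case (ii), $\Gamma$ contains $\exp(e\wedge v)$ for all $v$ in a subgroup of
finite index of $N^\perp$. This transformation takes $\varpi$ to
$\varpi\pm q(\varpi,v)e$. The kernel of $v\mapsto q(\varpi,v)$ is
$N\cap N^\perp=\Z e$. The resulting values of $t$ form a subgroup of $\C$ of
rank $\geq3$, and so they accumulate at $0$. \done

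\noindent{\bf Proof of Theorem \ref{main3}:}
(i) Cover a path from $X$ to $Y$ by finitely many balls $B$ as above. By
Proposition \ref{hk} and Theorem \ref{main2}, within each ball all
Picard-general members with Picard lattice $N$ have the same category.
Consecutive balls have such members in common.

(ii) If $X$ is not projective, one of the two cases of Proposition \ref{hk}
applies. By Theorem \ref{main2}, $X$ has the same category as the very general
member of a family of positive dimension. By (a), each isomorphism class occurs
at most countably often in this family.

Suppose that $X$ is projective, and that $\Coh(Y)$ is $\C$-linearly equivalent
to $\Coh(X)$. The simple objects are the skyscraper sheaves, and their groups
$\Ext^1$ show that $\dim Y=\dim X$. The image of an ample line bundle is a line
bundle whose powers have the same numbers of sections. Thus $Y$ is Moishezon
and K\"ahler, hence projective. Gabriel's theorem gives $Y\cong X$.

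(iii) An equivalence preserves line bundles, their tensor products, and the
numbers
\[ 2+\tfrac12q(L,L)=\dim\Hom(\cO,L)-\dim\Ext^1(\cO,L)+\dim\Hom(L,\cO). \]
So it induces an isometry of Picard lattices.

Conversely, an even negative definite lattice of rank $\leq10$ has a unique
primitive embedding in the K3 lattice, up to isometry (\cite{Ni}, Theorem
1.14.4). We may therefore identify $H^2(X,\Z)$ with $H^2(Y,\Z)$ so that
$\NS(X)=\NS(Y)=N$. After applying $-1$ and reflections in roots of $N$, we may
assume that the orientations of positive three-planes agree, and that the
effective roots agree.

By (i), we may replace $X$ by a very general nearby surface with Picard lattice
$N$. This does not change the effective roots. By (e), the $\Gamma$-orbit of
the period of $X$ is now dense in the ball $B$ of $Y$. If $\gamma$ takes this
period to $b\in B$, then $\gamma$ is a Hodge isometry which preserves the
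positive cones and the effective roots. By the Torelli theorem for K3 surfaces,
it is induced by an isomorphism $X\cong Y_b$. All these isomorphisms agree on
$\Hdg(X)=H^0\oplus N_\Q\oplus H^4$. Hence $X$ and $Y$ are both dense in the
family over $B$, and Theorem \ref{main2} applies. This proves Theorem
\ref{main3}. \done

\end{document}
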